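\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Sine}{\operatorname{Sine}_\beta}
\newcommand{\Airy}{\operatorname{Airy}_\beta}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Sharp point variance asymptotics in classical beta ensembles}
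\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $\beta>0$, we find the variance of the number of points of the Gaussian, Laguerre, Jacobi and Circular $\beta$ Ensembles in an interval, including its constant term, with a power saving error. The formula is uniform from microscopic to macroscopic intervals, and up to the edges. We also obtain the higher cumulants and the joint Laplace transform of the counting function. This proves a conjecture of Smith, Le Doussal, Majumdar and Schehr for these ensembles.
\end{abstract}

\section{Introduction}

We count points in the following ensembles, where $\beta>0$ is arbitrary.
\begin{itemize}
\item The three \emph{real ensembles} have $n$ points, with joint density proportional to
$$\prod_{j<k}|\lambda_j-\lambda_k|^\beta\prod_j e^{-\beta W(\lambda_j)/2}(1-\lambda_j)^{a_+}(1+\lambda_j)^{a_-}.$$
The Gaussian Ensemble lives on $\R$, with $W=2n\lambda^2$ and $a_\pm=0$. The Laguerre Ensemble lives on $(-1,\infty)$, with $W=2n\lambda$, $a_+=0$ and $a_->-1$. The Jacobi Ensemble lives on $(-1,1)$, with $W=0$ and $a_\pm>-1$. The parameters $a_\pm$ are fixed, and the limiting support is always $[-1,1]$.
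\item The Circular Ensemble has $n$ angles $\lambda_j$, with joint density proportional to $\prod_{j<k}|e^{i\lambda_j}-e^{i\lambda_k}|^\beta$. In this case we put $W=0$ and $a_\pm=0$.
\end{itemize}

For $\beta\in\{1,2,4\}$, explicit correlation functions give precise information on the counts. See Costin and Lebowitz \cite{CL} for the central limit theorem, Charlier \cite{Ch} and Charlier and Gharakhloo \cite{CG} for Laplace transforms at $\beta=2$, and Bothner and Buckingham \cite{BB} for the soft edge.

For general $\beta$, Killip \cite{Ki} proved a central limit theorem in the circular case. Najnudel and Vir\'ag \cite{NV} bounded the variance in the Circular and the Gaussian Ensembles by a constant times the logarithm of the rescaled length of the interval, uniformly in $n$. Feng, Tian and Wei \cite{FTW} then determined the circular variance up to $O(1)$. On the real line, Bourgade, Mody and Pain \cite{BMP} proved a central limit theorem for the counting function, and Lambert and Paquette \cite{LP} approximated it, in the Gaussian case, by a martingale up to a tight error. These results do not reach the constant term of the variance.

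That term, and the limits of the higher cumulants, were conjectured for all four ensembles by Smith, Le Doussal, Majumdar and Schehr \cite{SLMS}, following Forrester and Frankel \cite{FF} and Fyodorov and Le Doussal \cite{FL}. The closest earlier result is due to Chhaibi, M\'eliot, Najnudel and Nikeghbali \cite{CMNN}. They prove Fisher--Hartwig asymptotics for the Circular Ensemble, and deduce the conjecture for a fixed arc. They leave open the predictions for the other ensembles. Recent related work on the $\Sine$ process includes \cite{BSZ}, on Laplace transforms, and \cite{As}, on the pair correlation function.

Here we prove the conjecture for all four ensembles, uniformly in the interval. For instance, in the Gaussian Ensemble, the number of points between $\cos\theta$ and $\cos\theta'$ has variance
\begin{equation}\label{intro}
\frac{2}{\beta\pi^2}\left(\log\left[8n(\sin\theta\sin\theta')^{3/2}\,\frac{|\sin\frac{\theta-\theta'}2|}{\sin\frac{\theta+\theta'}2}\right]+\kappa_\beta\right)+O(D^{-c}).
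\end{equation}
The constant $\kappa_\beta$ is explicit, and $D\ge1$ is the smallest of the numbers of points that the semicircle law predicts inside the interval, to its left and to its right. Our circular statements overlap with \cite{CMNN}. We include them because the Circular Ensemble is used to identify the constants. We do not find the best exponent $c$, and we do not treat general potentials.

The proof uses no matrix model. Above the microscopic scale we use loop equations, in the manner of Johansson \cite{Jo} and of \cite{BMP,BSZ}. We then show that the microscopic scale contributes the same factor in every ensemble. For this we condition on the points outside a block, as in \cite{BEY}, and compare the gaps of two conditioned systems. Erd\H{o}s and Yau \cite{EY} made such a comparison for $\beta\ge1$ by parabolic regularity. We give a short argument, valid for all $\beta>0$, which combines two known ideas. The first is to drive two Langevin dynamics by the same noise, as in Funaki and Spohn \cite{FS} and in \cite{BEYY}. The second is that energy estimates give H\"older regularity in the critical dimension, as in Widman \cite{Wi}. To pass from gaps to positions, we use the slowly varying shifts of McBryan and Spencer \cite{MS}; see \cite{AS} for a related use of shifts.

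The results are stated in Section 2. They are proved in Section 3, apart from one proposition on the microscopic scale, to which Section 4 is devoted.

\section{Asymptotics for the classical ensembles and their scaling limits}

In the Gaussian, Laguerre and Jacobi cases, let $q(x)$ be $1/2$, $1+x$ and $1-x^2$ respectively. The equilibrium density is
$$\rho(x)=\frac{n\sqrt{1-x^2}}{\pi q(x)}\quad\text{on }(-1,1),$$
and $\rho=n/2\pi$ on the circle. The \emph{mass} of a set is the integral of $\rho$ over it. Let $N(I)$ be the number of points in $I$, and let $\nu=\sum_j\delta_{\lambda_j}-\rho(x)\,dx$. The centered counting function is
$$h(x)=\nu((-\infty,x])\quad\text{on the line},\qquad h(x)=-\frac1\pi\sum_j\Im\log(1-e^{i(x-\lambda_j)})\quad\text{on the circle}.$$
In both cases $h(x')-h(x)=\nu((x,x'])$.

For a real ensemble, and distinct points $x=\cos\theta$, $x'=\cos\theta'$ with $\theta,\theta'\in(0,\pi)$, set
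$$\Sigma(x,x')=\frac1{\beta\pi^2}\log\frac{\sin\frac{\theta+\theta'}2}{|\sin\frac{\theta-\theta'}2|},\qquad
\Sigma(x,x)=\frac{\log\big(4\pi\rho(x)(1-x^2)\big)}{\beta\pi^2},$$
$$\mu(x)=\frac{\alpha_-\theta-\alpha_+(\pi-\theta)}{2\pi},\qquad \alpha_\pm=\Big(\frac1\beta-\frac12\Big)\epsilon_\pm-\frac{2a_\pm}\beta .$$
Here $\epsilon_\pm=1$ if the edge $\pm1$ is soft, that is $q(\pm1)\ne0$, and $\epsilon_\pm=-1$ if it is hard. On the circle, set
$$\Sigma(x,x')=-\frac{\log|e^{ix}-e^{ix'}|}{\beta\pi^2},\qquad\Sigma(x,x)=\frac{\log n}{\beta\pi^2},\qquad\mu=0.$$

The Morris integral \cite[(1.17)--(1.18)]{FW} gives, in the Circular Ensemble and for real $t$,
\begin{equation}\label{morris}
\E e^{th(x)}=\prod_{j=0}^{n-1}\frac{\Gamma(1+\beta j/2)^2}{\Gamma(1+\frac{\beta j}2+\frac{it}{2\pi})\Gamma(1+\frac{\beta j}2-\frac{it}{2\pi})}
=A_\beta(t)\,n^{t^2/(2\beta\pi^2)}\big(1+O(1/n)\big).
\end{equation}
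The second equality defines $A_\beta$. It holds because the logarithm of the $j$th factor is $t^2/(2\beta\pi^2j)+O(j^{-2})$. The function $\log A_\beta$ is even and holomorphic for $|t|<2\pi$. Let $k_p$ be its $p$th derivative at $0$. Then $k_p=0$ for odd $p$. If $\Psi=\Gamma'/\Gamma$, we have
$$k_2=\frac{\kappa_\beta}{\beta\pi^2},\qquad\kappa_\beta=\lim_{n\to\infty}\Big(\frac\beta2\sum_{j=0}^{n-1}\Psi'(1+\beta j/2)-\log n\Big),$$
$$k_p=\frac{2(-1)^{p/2+1}}{(2\pi)^p}\sum_{j\ge0}\Psi^{(p-1)}(1+\beta j/2)\qquad(p=4,6,\dots).$$
The constant called $c_\beta$ in \cite{SLMS} is $\kappa_\beta+\log2$.

All constants below may depend on $\beta$ and $a_\pm$. They never depend on $n$ or on the position of the points at which $h$ is evaluated. Our main result is the following.

\begin{theorem}\label{main}
There is $c>0$ with the following property. Let $I=(x,x']$, where $-1<x<x'<1$, or let $I$ be an arc with endpoints $x,x'$. Let $D$ be the smallest mass among $I$ and the components of its complement, and assume $D\ge1$. Then
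$$\Var N(I)=\Sigma(x,x)+\Sigma(x',x')-2\Sigma(x,x')+\frac{2\kappa_\beta}{\beta\pi^2}+O(D^{-c}),$$
and for $p\ge3$ the $p$th cumulant of $N(I)$ is $2k_p+O_p(D^{-c})$. If $I$ is a half-line with endpoint $x$, and $D\geq 1$ is defined in the same way, then the variance is $\Sigma(x,x)+\kappa_\beta/(\beta\pi^2)+O(D^{-c})$ and the $p$th cumulant is $k_p+O_p(D^{-c})$.
\end{theorem}

In the Gaussian case this is \eqref{intro}. We will deduce it from the following estimate.

\begin{theorem}\label{laplace}
Fix $m\ge1$ and $T>0$. Suppose that the points $x_1,\dots,x_m$ cut $[-1,1]$, or the circle, into pieces of mass at least $D\ge1$. Then for $t_1,\dots,t_m\in[-T,T]$,
$$\log\E\exp\sum_jt_jh(x_j)=\sum_jt_j\mu(x_j)+\frac12\sum_{j,k}t_jt_k\Sigma(x_j,x_k)+\sum_j\log A_\beta(t_j)+O(D^{-c}),$$
where $c>0$ and the implicit constant may depend on $m$ and $T$.
\end{theorem}

Recall that the circular points $n\lambda_j$ converge in law to the $\Sine$ process \cite{KS}. The top Gaussian points $2n^{2/3}(\lambda_j-1)$ converge jointly in law to those of the $\Airy$ process \cite{RRV}.

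\begin{corollary}
As $x\to\infty$,
\begin{align*}
\Var\operatorname{Card}(\Sine\cap[0,x])&=\frac2{\beta\pi^2}(\log x+\kappa_\beta)+O(x^{-c}),\\
\Var\operatorname{Card}(\Airy\cap(-x,\infty))&=\frac1{\beta\pi^2}\big(\log(8x^{3/2})+\kappa_\beta\big)+O(x^{-c}).
\end{align*}
For $p\ge3$, the $p$th cumulants are $2k_p+O_p(x^{-c})$ and $k_p+O_p(x^{-c})$ respectively.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to the arc $(0,x/n]$ and to the half-line $(1-x/(2n^{2/3}),\infty)$, and let $n\to\infty$. The counts converge in law for all $x$ outside a countable set. Their moments converge too, since their exponential moments are bounded by Theorem \ref{laplace}. The exceptional values of $x$ follow by monotone convergence.
\end{proof}

\section{Estimates for the smoothed counting function}

We write $A\ll B$ for $A=O(B)$, and $A\asymp B$ if $A\ll B\ll A$. For $\Im z>0$, define on the line
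$$L(z)=\int\log(z-\lambda)\,d\nu(\lambda),\quad J(z)=z-\sqrt{z^2-1},\quad r(z)=\frac{2n\sqrt{z^2-1}}{q(z)},\quad\eta(z)=\Im z,$$
where $\sqrt{z^2-1}\sim z$ at infinity. On the circle, define
$$L(z)=\sum_j\log(1-e^{i(z-\lambda_j)}),\quad J(z)=e^{iz},\quad r(z)=in,\quad\eta(z)=\min(\Im z,1).$$
Let $\Delta=L'$. The function $h(z)=-\Im L(z)/\pi$ is the Poisson integral of $h$. When $\nu$ is integrated over $\R$ in the circular case, it is extended periodically.

\emph{The strip} is the set $\{|\Re z|\le1,\ \Im z>0\}$ for the real ensembles, and the upper half-plane for the circle. Put $\cN(z)=|r(z)|\Im z$. In the strip, for $y\le y'\le10$, the quantity $\cN(x+iy)$ is comparable to the mass of $[x-y,x+y]$, and
\begin{equation}\label{doubling}
(y'/y)^{1/2}\ll\cN(x+iy')/\cN(x+iy)\ll(y'/y)^{3/2}.
\end{equation}
Let $s(x)$ be the smallest $s$ for which $[x-s,x+s]$ has mass $1$, and let $\hat x=x+is(x)$. Thus $\cN(\hat x)\asymp1$. By \eqref{doubling}, the hyperbolic distance between $\hat x$ and $\hat x'$ is $O(\log(2+\ell))$, where $\ell$ is the mass of $[x,x']$.

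We compare $L$ with the Gaussian field
$$\cL(z)=\fm(z)+\sqrt{\frac2\beta}\sum_{k\ge1}\xi_k\frac{J(z)^k}{\sqrt k}.$$
On the line, the $\xi_k$ are independent standard real Gaussians and $\fm=\alpha_+\log(1-J)+\alpha_-\log(1+J)$. On the circle, they are standard complex Gaussians and $\fm=0$. Let $\fh=-\Im\cL/\pi$. Its mean has boundary values $\mu$, and
\begin{equation}\label{covh}
\Cov(\fh(z),\fh(w))=\frac1{\beta\pi^2}\log\frac{|1-J(z)J(w)|}{|1-J(z)\overline{J(w)}|},
\end{equation}
with the numerator replaced by $1$ on the circle. For $|\zeta|\le1$, the function $\log(1-\zeta J(z))$ has bounded imaginary part in the upper half-plane, so its derivative is $O(1/\Im z)$. Consequently,
\begin{equation}\label{lip}
\text{the mean and all covariances of $\cL(z)$ are Lipschitz in $z$ for the hyperbolic metric.}
\end{equation}

\begin{proposition}\label{smooth}
Let $w_1,\dots,w_m$ be in the strip, and assume that $m=1$ or that all $\Im w_j\le10$. Suppose that $\cN_0=\min(n,\cN(w_1),\dots,\cN(w_m))$ is bounded below. Then for bounded complex numbers $b_j$,
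$$\log\E\exp\Re\sum_jb_jL(w_j)=\log\E\exp\Re\sum_jb_j\cL(w_j)+O(\cN_0^{-1/2}).$$
\end{proposition}

\begin{proof}
Write $\Re\sum b_jL(w_j)=\int f\,d\nu$, where $f(\lambda)=\Re\sum b_j\log(w_j-\lambda)$, or its circular analogue. Let $\E_f$ be the expectation for the ensemble reweighted by $\exp\int f\,d\nu$, and let $\eta_0=\min_j\eta(w_j)$. Until the last step, we replace the hypotheses on the heights by the condition $|w_j|\ll1+\eta_0$ on the line. Let $\Omega=\{\Im z>0,\ |\Re z|\le1+\Im z\}$, or the upper half-plane on the circle. We consider $z\in\Omega$ with $\eta=\eta(z)\ge\eta_0/2$.

\medskip\noindent\textbf{The loop equation.}
Let $S(z)=\sum_j(z-\lambda_j)^{-1}$, or $\sum_j\frac12\cot\frac{z-\lambda_j}2$ on the circle. Then $\Delta=S-S_0$, where $S_0=(W'-r)/2$ is the same transform of $\rho$. We use the vector field
$$\psi_z(\lambda)=\frac{q(\lambda)}{q(z)(z-\lambda)}=\frac1{z-\lambda}-\ell_z(\lambda).$$
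Here $\ell_z(\lambda)$ equals $0$, $1/(1+z)$ and $(z+\lambda)/(z^2-1)$ in the three real ensembles. On the circle we take $\psi_z(\lambda)=\frac12\cot\frac{z-\lambda}2+\frac i2$. In all cases $|\psi_z(\lambda_j)|\ll1/\eta$, and $\psi_z$ vanishes at hard edges.

On the line, direct computation in each ensemble gives
$$\sum_{j,k}\frac{\psi_z(\lambda_j)-\psi_z(\lambda_k)}{\lambda_j-\lambda_k}-\sum_j(\psi_zW')(\lambda_j)=S^2-n^2\ell_z'-\sum_j(\psi_zW')(\lambda_j)=\Delta(\Delta-r)=:P.$$
On the circle, $1/(\lambda_j-\lambda_k)$ becomes $\frac12\cot\frac{\lambda_j-\lambda_k}2$, and the double sum is $S^2+n^2/4=P$. Integration by parts therefore gives, for $G$ smooth and bounded with bounded gradient,
\begin{equation}\label{loop}
\E_f\Big[G\Big(\frac\beta2P+\sum_jg_z(\lambda_j)\Big)+\sum_j\psi_z(\lambda_j)\partial_jG\Big]=0,
\end{equation}
where
$$g_z=\Big(1-\frac\beta2\Big)\psi_z'+\psi_z\Big(f'-\frac{a_+}{1-\lambda}+\frac{a_-}{1+\lambda}\Big).$$

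We now integrate $g_z$ against $\rho$ and against $\nu$. On the line, partial fractions and the identity $\frac1\pi\int_{-1}^1\frac{\sqrt{1-\lambda^2}}{z-\lambda}d\lambda=J(z)$ give
\begin{align}
\int\frac{\psi_z(\lambda)}{w-\lambda}\rho(\lambda)\,d\lambda&=r(z)\,\partial_z\log(1-J(z)J(w)),\label{pfrho}\\
\int\frac{\psi_z(\lambda)}{w-\lambda}\,d\nu(\lambda)&=\frac{\Delta(z)-q(w)\Delta(w)/q(z)}{w-z}=\frac{\Delta(z)-\Delta(w)}{w-z}-\ell_z(w)\Delta(w).\label{pfnu}
\end{align}
We apply these with $w=w_j$, $\bar w_j$, or $\pm1$. For \eqref{pfnu} only hard edges occur, and then the term containing $q(w)$ is absent. We also use $\int\psi_z'\rho=-\int\psi_z\rho'$ and $\int\psi_z'\,d\nu=-\Delta'(z)$. On the circle, $f'=-\Re\sum b_j\psi_{w_j}$, and the partial fractions are replaced by
$$\psi_z\psi_w=-i\,\frac{J(w)\psi_z-J(z)\psi_w}{J(z)-J(w)},\qquad\psi_z\overline{\psi_w}=\frac{J(z)\overline{J(w)}}{1-J(z)\overline{J(w)}}\,(1+i\psi_z-i\overline{\psi_w}).$$
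In every case we obtain
\begin{equation}\label{det}
\int g_z\rho=\frac\beta2\,r(z)\fd(z),\qquad\fd(z):=\fm'(z)+\partial_z\Cov\Big(\cL(z),\Re\sum_jb_j\cL(w_j)\Big)\ll\frac1\eta .
\end{equation}
Note that $\fd(z)$ is the mean of $\cL'(z)$ under the reweighted Gaussian law.

\medskip\noindent\textbf{A bound for $\Delta$.}
Set $U=\eta^{-1}\big(|r(z)|+|\Delta(z)|+\sum_j|\Delta(w_j)|\big)$. Since $|\Im S_0|\le|r|/2$, we have
$$\sum_j|\partial_j\Delta(z)|\le|\Im S(z)|/\Im z\ll U.$$
The same argument bounds $\Delta'(z)$. It also bounds the divided difference in \eqref{pfnu}, and its circular analogue, when $|w-z|\le\eta/2$, because then $|w-\lambda|\asymp|z-\lambda|$. When $|w-z|>\eta/2$, that term is $O(U)$ directly. (On the circle these distances are taken modulo $2\pi$.) Also $|\ell_z(w)|\ll1/\eta$. Hence
$$\sum_jg_z(\lambda_j)\ll U,\qquad\sum_j|\psi_z(\lambda_j)||\partial_jP|\ll U^2.$$
Taking $G=P\bar P^2$ in \eqref{loop} gives $\E_f|P|^4\ll\E_f[|P|^3U+|P|^2U^2]$, so that $\|P\|_4\ll\|U\|_4$.

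Next, $\Im(r-\Delta)=\Im(W'-S_0-S)\ge\frac12\Im r$. We have $\Im r\gg|r|$ in $\Omega$, except in the Laguerre case for $\Im z\ge10$, where $|\Delta|\le2n/\Im z\le|r|/2$. Thus $|\Delta-r|\gg|\Delta|+|r|$ throughout $\Omega$. With $d(z)=\|\Delta(z)\|_4$ and $d_*=\max_jd(w_j)$, it follows that
$$d(z)\big(d(z)+|r(z)|\big)\ll\big(|r(z)|+d(z)+d_*\big)/\eta .$$
So $d(z)\ll1/\eta$ whenever $d(z)\ge d_*$. Applying this first to the $w_j$ at which $d_*$ is attained, we conclude that
\begin{equation}\label{locallaw}
\|\Delta(z)\|_4\ll1/\eta_0\qquad(z\in\Omega,\ \eta(z)\ge\eta_0/2).
\end{equation}
In particular, without reweighting, $\|\Delta(z)\|_4\ll1/\eta(z)$ on all of $\Omega$.

\medskip\noindent\textbf{Integration along vertical lines.}
Let $z$ be one of the lowest points $w_j$. By \eqref{locallaw}, and Cauchy's formula on the disc of radius $\eta_0/2$ about $z$, both $\E_f|\Delta(z)|^2$ and $\E_f|\int g_z\,d\nu|$ are $O(\eta_0^{-2})$. So \eqref{loop} with $G=1$ and \eqref{det} give
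\begin{equation}\label{mean}
\E_f\Delta(z)=\fd(z)+O\big(\eta_0^{-2}|r(z)|^{-1}\big).
\end{equation}

Now replace each $w_j$ by $w_j(y)=\Re w_j+i\max(y,\Im w_j)$. The points that move with $y$ are the lowest ones. By \eqref{mean}, the $y$-derivative of the difference between the two logarithms in the proposition is bounded by a constant times the sum of $\eta(w_j(y))^{-2}|r(w_j(y))|^{-1}$ over the moving points. By \eqref{doubling}, its integral over $y\le10$ is $O(1/\cN_0)$.

In the Gaussian and Laguerre cases, the integral over $y\ge10$ is $O(1/n)$, and both logarithms tend to $0$ as $y\to\infty$ by dominated convergence. In the Jacobi case we stop at $y=n^2$, and on the circle at $y=2\log(2n)$. Beyond these heights $L=O(1/n)$, so both logarithms are $O(1/n)$. The integral from $10$ to these heights is $O(\log(2n)/n)$. This proves the proposition.
\end{proof}

We next allow real points, at the price of a bounded error. For $1<\pm x\le\infty$, let $\hat x$ be the point $\pm1+is(\pm1)$. For $z$ in the strip with $s(\Re z)\le\Im z\le10$, let $\hat z=z$. We call such points $z$, and all real points, \emph{admissible}.

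\begin{lemma}\label{rough}
For admissible $z_1,\dots,z_m$ and bounded real $t_j$,
$$\log\E\exp\sum_jt_jh(z_j)=\log\E\exp\sum_jt_j\fh(\hat z_j)+O(1).$$
\end{lemma}

\begin{proof}
With $g(\xi)=-\frac1\pi\arctan(1/\xi)$, we have
\begin{equation}\label{theta}
h(x)-h(x+iy)=\int_\R g\Big(\frac{\lambda-x}y\Big)\,d\nu(\lambda).
\end{equation}
Moreover $|2g(\xi)-g(\xi/2)|\ll\log\frac{\xi^2+4}{\xi^2+1}$. Take $x\in[-1,1]$, or $x$ on the circle, and put $s=s(x)$ and $\xi=(\lambda-x)/s$. The integral of this logarithm against $\rho$ is $O(1)$. Therefore
$$|h(x)-2h(x+is)+h(x+2is)|\le C\Re\big(L(x+2is)-L(x+is)\big)+C.$$
We insert the resulting upper and lower bounds for each $t_jh(z_j)$ with $z_j$ real, and apply Proposition \ref{smooth}. By \eqref{lip}, the differences $\cL(x+2is)-\cL(x+is)$ change the Gaussian expression by $O(1)$.

For $x>1$, we use $h(1)\le h(x)\le0$. The two bounds give the same result up to $O(1)$. Indeed, $|\Im J|\ll1-|J|$ at $1+is(1)$, so the covariances \eqref{covh} of $\fh$ at this point are bounded. The case $x<-1$ is the same.
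\end{proof}

By \eqref{lip}, this has the following consequence. Reweight the ensemble by $\exp\sum t_jh(z_j)$, with $z_j$ admissible, and write $\E^*$ for the new expectation. If $z,z'$ are admissible and $t$ is bounded, then
\begin{equation}\label{rigid}
\log\E^*e^{t(h(z)-h(z'))}\ll1+\operatorname{dist}_{\rm hyp}(\hat z,\hat z').
\end{equation}
In particular, we recover the bounds of \cite{NV} for arbitrary intervals.

The key statement is that smoothing at one point removes a universal factor.

\begin{proposition}\label{key}
Fix $m$ and $T$. There are $\varepsilon,c>0$ such that the following holds for large $D$, with $K=\lfloor D^{1/4}\rfloor$ and $M=K^\varepsilon$. Let $z_2,\dots,z_m$ be admissible, and let $x$ be separated from each edge and each $\Re z_j$ by a mass at least $D$. On the circle, assume also $n\ge D$. For $t,t_2,\dots,t_m\in[-T,T]$ and $H=\sum_{j\ge2}t_jh(z_j)$,
$$\log\E e^{th(x)+H}=\log\E e^{th(x+iM/\rho(x))+H}+\log A_\beta(t)+\frac{t^2\log(4\pi M)}{2\beta\pi^2}+O(D^{-c}).$$
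\end{proposition}

We prove it in Section \ref{sec4}. Under its hypotheses, the distance from $x$ to the edges and to the points $\Re z_j$ is $\gg D/\rho(x)$. Let us first deduce the two theorems.

\begin{proof}[Proof of Theorem \ref{laplace}]
For large $D$, use Proposition \ref{key} to replace the points $x_j$, one at a time, by $z_j=x_j+iM/\rho(x_j)$. Then apply Proposition \ref{smooth}, whose error is $O(M^{-1/2})$. From \eqref{covh} we get, up to errors $O(M/D)$,
$$\E\fh(z_j)=\mu(x_j),\qquad\Cov(\fh(z_j),\fh(z_k))=\Sigma(x_j,x_k)-\one_{j=k}\frac{\log(4\pi M)}{\beta\pi^2}.$$
The terms in $\log(4\pi M)$ cancel, and the theorem follows. For bounded $D$, use Lemma \ref{rough} and the same computation with $\hat x_j$ in place of $z_j$, up to errors $O(1)$.
\end{proof}

We will use the two-constants theorem in the following form. If $\phi$ is holomorphic in a disc, with $|\phi|\le C_1$ in the disc and $|\phi|\le C_2\leq C_1$ on a diameter, then
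\begin{equation}\label{two}
|\phi|\le\sqrt{C_1C_2}\quad\text{on the concentric disc of one third of the radius.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Y=h(x')-h(x)$, or $Y=\pm h(x)$ for a half-line. Suppose that $\sigma\ge1$ and $\E e^{|Y|/\sigma}\ll1$. Then $\log\E e^{tY}$ is holomorphic and bounded on a disc of radius $\asymp1/\sigma$. By \eqref{two} and Cauchy's formula, if it agrees with another bounded holomorphic function up to $O(D^{-c})$ on the real diameter, then the $p$th derivatives at $0$ agree up to $O_p(D^{-c/2}\sigma^p)$. So Theorem \ref{laplace} gives the result whenever Lemma \ref{rough} allows us to take $\sigma^2\ll\log(2+D)$. This covers half-lines and arcs.

For an interval on the line, associate with each endpoint the smaller of the masses on its two sides. Call these numbers $d\ge d'$, and name the endpoints so that $d$ belongs to $x$ and $d'$ to $x'$. By Lemma \ref{rough}, we can take $\sigma^2\ll\log(2+\min(d,\ell))$, where $\ell$ is the mass of $I$. Since $D=\min(d',\ell)$, it remains to treat the case where $d$ is large and $1\le d'\le d^{1/2}$.

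Suppose that $d'$ is the mass of $[x',1]$; the other edge is treated identically. Put $\vartheta=\sqrt{1-x}$ and $\vartheta'=\sqrt{1-x'}$. Then $\vartheta'/\vartheta\ll(d'/d)^{1/3}\le d^{-1/6}$, and $\Sigma(x,x')\ll\vartheta'/\vartheta$. Let $\sigma^2=\log d$. We claim that for real $|t|\le1/\sigma$,
\begin{equation}\label{decouple}
\log\E e^{th(x')-th(x)}-\log\E e^{th(x')}-\log\E e^{-th(x)}\ll d^{-c}.
\end{equation}
Given this, the argument above shows that the cumulants of $Y$ are the sums of those of $h(x')$ and $-h(x)$, up to $O_p(d^{-c})$ with a smaller $c$. The result for half-lines then completes the proof.

By Proposition \ref{key}, with $D=d/2$, it is enough to prove \eqref{decouple} with $h(x)$ replaced by $h(w)$, where $w=x+iy$ and $y=M/\rho(x)$. Let $y$ increase from this value. Let $\E_1$ and $\E_2$ correspond to the weights $e^{th(x')-th(w)}$ and $e^{-th(w)}$. The $y$-derivative of the left side is $\frac t\pi\Re(\E_1\Delta(w)-\E_2\Delta(w))$.

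By Proposition \ref{smooth} and Lemma \ref{rough}, both reweighted laws have densities bounded in $L^2$ with respect to the original law. By the unweighted case of \eqref{locallaw}, they satisfy $\|\Delta(z)\|_2\ll1/\Im z$ on $\Omega$. Under $\E_1$, equation \eqref{loop} with $G=1$ holds with one additional term $\gamma\psi_z(x')$, which comes from the jump of the weight at $x'$. The number $\gamma$ does not depend on $z$.

To bound $\gamma$, take $z=\hat x'$ and $s=s(x')$, so that $s\ll\vartheta'^2$ and $|w-z|\asymp|w-1|$. By \eqref{pfnu} and \eqref{det}, the other terms of the equation are
$$\ll\frac{|r(z)|}s+\frac{|q(w)|}{|q(z)|\,y\,|w-1|}.$$
Multiply by $s|q(z)|$, and use $1/y\ll|r(w)|$. This gives
$$|\gamma q(x')|\ll n\vartheta'+ns\,\frac{|w^2-1|^{1/2}}{|w-1|}\ll n\vartheta'.$$
Now take $z=w$. As in \eqref{mean},
$$\E_1\Delta(w)-\E_2\Delta(w)\ll\frac1{y^2|r(w)|}+\frac{\vartheta'}{|w^2-1|^{1/2}|w-1|}.$$
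Integrating in $y$ as in Proposition \ref{smooth} gives $O(M^{-1/2}+\vartheta'/\vartheta)$. This proves \eqref{decouple}.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{sec4}

Throughout this section $K$ is large, $\Lambda=\log^2K$, and $F\lesssim G$ means $|F|\le C\Lambda^CG$. We put
$$\theta=\min(\beta/2,1/3),\qquad M=K^\varepsilon\ \text{ with }0<\varepsilon\le\theta/20,\qquad p_y(x)=\frac y{\pi(x^2+y^2)}.$$
The first four subsections concern an abstract class of point configurations. In the last one, we show that the conditioned ensembles belong to this class.

\subsection{Local gases}

Let $A=2T+2$, and fix $B\ge1$. Consider a random vector $(x_i)_{|i|<3K}$ with increasing coordinates, which has a density. Write $u_i=x_i-i$. A \emph{tilt} is a real vector $a$ with $\sum|a_i|\le A$, and $\E^a$ is the expectation reweighted by $\exp\sum a_iu_i$. We call the vector a \emph{local gas} if the following conditions hold.
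\begin{enumerate}
\item[(i)] We have $|u_i|\le2\Lambda$ for all $i$, and $\E e^{A|u_0|}\le K^B$.
\item[(ii)] For $|i|<2K$, we have $\E[\partial_iG]=-\E[Gf_i]$ for all Lipschitz functions $G$, where $f_i$ is integrable and
$$f_i=\beta\sum_{0<|j-i|\le K}\frac1{x_i-x_j}+e_i.$$
\item[(iii)] For every tilt $a$, we have $\E^ae_i^2\le\Lambda^3/K^2$.
\end{enumerate}
Under $\E^a$, condition (ii) holds with $f_i+a_i$ in place of $f_i$.

\begin{lemma}\label{repulsion}
For every tilt and $|i|\le3K/2$, we have $\E^a(x_{i+1}-x_i)^{-1-\theta}\lesssim1$.
\end{lemma}

\begin{proof}
Let $s=x_{i+1}-x_i$ and $g=(s+\tau)^{-\theta}$, with $\tau>0$. Put $G_j=g\cdot(1-x_j+x_{i+1})_+$ for $j>i$, and $G_j=0$ for $j\le i$. By (i), $G_j$ vanishes unless $i<j\le i+5\Lambda$. Summing the identities (ii) gives
$$0=\E^a\Big[\sum_j\partial_jG_j+\beta\sum_{0<j-l\le K}\frac{G_j-G_l}{x_j-x_l}+\sum_jG_j(a_j+e_j)\Big].$$
The term $\partial_{i+1}G_{i+1}$ and the pair $(i,i+1)$ contribute at least $(\beta-\theta)(s+\tau)^{-1-\theta}$. The other pairs with $l\le i<j$ contribute nonnegative amounts. The remaining derivatives and pairs contribute at least $-C\Lambda^2g$. Hence
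$$\E^a(s+\tau)^{-1-\theta}\le\E^a[V(s+\tau)^{-\theta}]$$
for a variable $V$ with $\|V\|_2\lesssim1$. Apply H\"older's inequality and let $\tau\to0$.
\end{proof}

\subsection{Comparison of the gaps}

\begin{lemma}\label{coupling}
Let $(X,Y)$ and $(X',Y')$ be pairs of random vectors in $\R^d$. Assume that $X,X'$ are bounded, and that $Y,Y'\in L^p$ for some $p>1$. Suppose that $\E\nabla G(X)=-\E[G(X)Y]$ for all smooth Lipschitz $G$, and likewise for $(X',Y')$. Then the two pairs can be coupled so that
$$\E\langle Q(X-X'),Y-Y'\rangle=0\quad\text{for every symmetric matrix }Q.$$
\end{lemma}

\begin{proof}
Let $X_\tau=X+\tau Z$, where $Z$ is an independent standard Gaussian vector. The logarithmic gradient $b$ of the density of $X_\tau$ is Lipschitz, because $X$ is bounded. The hypothesis gives $b(X_\tau)=\E[Y\mid X_\tau]$. Define $X'_\tau$ and $b'$ in the same way.

Solve $d\xi=b(\xi)\,dt+\sqrt2\,d\mathsf B$ and $d\xi'=b'(\xi')\,dt+\sqrt2\,d\mathsf B$ with the same Brownian motion $\mathsf B$, starting from the laws of $X_\tau$ and $X_\tau'$. These laws are invariant, and
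$$\frac d{dt}\langle Q(\xi-\xi'),\xi-\xi'\rangle=2\langle Q(\xi-\xi'),b(\xi)-b'(\xi')\rangle.$$
The expectation of the quadratic form stays bounded in time. Stopping at a uniform time in a long interval, we get a coupling of $X_\tau$ and $X'_\tau$ with
$$|\E\langle Q(X_\tau-X'_\tau),b(X_\tau)-b'(X'_\tau)\rangle|\le\tau\|Q\|\quad\text{for all symmetric }Q.$$
Sample $(X,Y)$ given $X_\tau$ and $(X',Y')$ given $X'_\tau$, conditionally independently. We may then replace $b(X_\tau)-b'(X'_\tau)$ by $Y-Y'$. By H\"older's inequality, replacing $X_\tau-X'_\tau$ by $X-X'$ costs $O(\tau\|Q\|)$. Finally, take a subsequential weak limit as $\tau\to0$. The expectation passes to the limit by uniform integrability.
\end{proof}

\begin{lemma}\label{gaps}
Let $x,x'$ be local gases, let $|k|\le3\Lambda$, and let $a$ be a tilt supported in $[-K,K]$. Reweight $x$ by $\exp\sum a_iu_{k+i}$, and $x'$ by $\exp\sum a_iu'_i$. The reweighted gases can be coupled so that $v_i=u_{k+i}-u'_i$ satisfies
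$$\E(v_{i+1}-v_i)^2\lesssim K^{-\theta/4}\qquad(|i|\le K^{1/4}).$$
\end{lemma}

\begin{proof}
Shift the indices and positions of the first gas by $k$, so that $v_i=x_i-x_i'$. Apply Lemma \ref{coupling} to $X=(x_i)_{|i|\le K}$ and $Y=(f_i+a_i)_{|i|\le K}$, and to their analogues for $x'$. Lemma \ref{repulsion} shows that $Y,Y'\in L^{1+\theta}$. Extend the coupling to the remaining coordinates. The tilts cancel in $Y-Y'$, and
$$Y_i-Y_i'=-\beta\sum_{0<|j-i|\le K}b_{ij}(v_i-v_j)+e_i-e_i',\qquad b_{ij}=\frac1{(x_i-x_j)(x'_i-x'_j)}>0.$$

Let $K^{1/4}\le y\le K^{1/2}$ and $\varphi_i=p_y(i)\one_{|i|\le K}$. Set $v_i=0$ for $|i|>2K$. Let $w_i=v_i-\bar v$, where $\bar v=\sum\varphi_iv_i/\sum\varphi_i$, and define
$$V(y)=\E\sum_i\varphi_iw_i^2.$$
Since $\sum\varphi_iw_i=0$, we have $V'=\E\sum(\partial_y\varphi_i)w_i^2$. In particular $|V'|\le V/y$.

Take for $Q$ the matrix of the quadratic form $v\mapsto\sum\varphi_iw_i^2$. Since $w_i\lesssim1$, Lemma \ref{coupling} and (iii) give
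\begin{equation}\label{energy}
\E\sum_{0<j-i\le K}b_{ij}T_{ij}\lesssim\frac1K,\qquad
T_{ij}=\frac{\varphi_i+\varphi_j}2(v_i-v_j)^2+\frac{\varphi_i-\varphi_j}2(w_i^2-w_j^2).
\end{equation}
We write $d=j-i$, and split the sum at $d_0=y^{2/3}$.

\medskip\noindent\textbf{Pairs with $d<d_0$.}
Put $s=x_j-x_i$, $s'=x'_j-x'_i$ and $g=|v_i-v_j|=|s-s'|$. If exactly one index lies in $[-K,K]$, then $b_{ij}T_{ij}\lesssim yK^{-2}(1/s+1/s')$. By Lemma \ref{repulsion}, these pairs contribute $\lesssim d_0^2y/K^2\le y^{-5/3}$.

If both indices lie in $[-K,K]$, then $|\varphi_i-\varphi_j|\le(d/y)(\varphi_i+\varphi_j)$. With $\delta=16\Lambda d/y$, it follows that
$$b_{ij}T_{ij}\ge\frac{\varphi_i+\varphi_j}2\,b_{ij}(g^2-g\delta)\ge\frac{\varphi_i+\varphi_j}2\Big(\frac{b_{ij}g^2}2-b_{ij}g\delta\,\one_{g<2\delta}\Big).$$
For $d\ge8\Lambda$ we have $b_{ij}\le4/d^2$, so the subtracted term in the parentheses is $\lesssim y^{-2}$. For $d<8\Lambda$ we use $g\le\max(s,s')$, which bounds it by $2\delta^{1+\theta}\min(s,s')^{-1-\theta}$. Its expectation is then $\lesssim y^{-1-\theta}$, by Lemma \ref{repulsion}.

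Altogether, the pairs with $d<d_0$ contribute at least $\mathcal E/4$, up to an error $\lesssim d_0y^{-2}+y^{-1-\theta}\lesssim y^{-1-\theta}$, where
$$\mathcal E=\E\sum_{\substack{|i|,|j|\le K\\0<j-i<d_0}}(\varphi_i+\varphi_j)\,b_{ij}(v_i-v_j)^2.$$

\medskip\noindent\textbf{Pairs with $d\ge d_0$.}
Here $b_{ij}-d^{-2}\lesssim d^{-3}$ and $T_{ij}\lesssim\varphi_i+\varphi_j$. We can therefore replace $b_{ij}$ by $d^{-2}$, and drop the restriction $d\le K$, at a cost $\lesssim d_0^{-2}+1/K\lesssim y^{-4/3}$.

For the first term of $T_{ij}$, we use
$$\frac{p_y(i)+p_y(j)}{p_y(i)p_y(j)}=\frac{\pi(i^2+j^2+2y^2)}y\ge\frac{\pi d^2}{2y},\qquad
\sum_{i<j}\varphi_i\varphi_j(v_i-v_j)^2=\sum_j\varphi_j\sum_i\varphi_iw_i^2 .$$
We have $\sum\varphi_j=1+O(y/K)$, and the pairs with $d<d_0$ contribute $\lesssim d_0/y$ to the last sum. So the first term gives at least $\pi V/(4y)$, up to an error $\lesssim y^{-4/3}$.

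The second term gives
$$\frac12\,\E\sum_iw_i^2\sum_{d\ge d_0}\frac{2\varphi_i-\varphi_{i+d}-\varphi_{i-d}}{d^2}.$$
Replacing $\varphi$ by $p_y$ costs $\lesssim y/(Kd_0)$. Put $F_d(i)=(2p_y(i)-p_y(i+d)-p_y(i-d))/d^2$ for real $d>0$. The Fourier transform shows that $\int_0^\infty F_d\,dd=-\pi\partial_yp_y$. In $\ell^1(\mathbb Z)$, we have $\|F_d\|\ll y^{-2}$ and $\|\partial_dF_d\|\ll1/(yd^2)$. Hence $\sum_{d\ge d_0}F_d$ differs from this integral by $O(d_0/y^2+1/(yd_0))$ in $\ell^1(\mathbb Z)$. Also $\sum_{|i|>K}|\partial_yp_y(i)|\ll1/K$. So the second term gives $-\frac\pi2V'$, up to an error $\lesssim y^{-4/3}$.

\medskip\noindent\textbf{Conclusion.}
Inserting these estimates in \eqref{energy}, we obtain
\begin{equation}\label{ode}
\frac{\mathcal E}4+\frac\pi{4y}V-\frac\pi2V'\le C\Lambda^Cy^{-1-\theta}.
\end{equation}
Since $\mathcal E\ge0$, this implies $(y^{-1/2}V)'\ge-C\Lambda^Cy^{-3/2-\theta}$. We integrate from $K^{1/4}$ to $K^{1/2}$ and use $V\lesssim1$, to get $V(K^{1/4})\lesssim K^{-1/8}+K^{-\theta/4}\lesssim K^{-\theta/4}$.

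At $y=K^{1/4}$, inequality \eqref{ode} and the bound $|V'|\le V/y$ now give $y\mathcal E\lesssim K^{-\theta/4}$. For $|i|\le y$ we have $y\varphi_i\ge1/2\pi$ and $b_{i,i+1}\ge(4\Lambda+1)^{-2}$. The lemma follows.
\end{proof}

\subsection{The characteristic function of one point}

\begin{lemma}\label{shift}
There is $c>0$ such that for every tilt, $|k|\le3\Lambda$ and $\xi\in\R$,
$$|\E^ae^{i\xi u_k}|\lesssim K^{-c\xi^2}+(1+\xi^2)K^{-1/4}.$$
\end{lemma}

\begin{proof}
Let $\ell=K^{1/4}$ and $\langle x\rangle=\ell+|x|$. Choose a smooth function $\alpha$ of $\log|x|/\log K$, equal to $1$ for $|x|\le\ell$ and to $0$ for $|x|\ge K^{1/2}$. Then $\alpha^{(j)}(x)\ll\langle x\rangle^{-j}/\log K$ for $j=1,2,3$. Write $H_\alpha(x,x')=(\alpha(x)-\alpha(x'))/(x-x')$, and set
$$\partial_\alpha=\sum_i\alpha(x_i)\partial_i,\qquad Y=\sum_i\big(\alpha'(x_i)+a_i\alpha(x_i)\big)+\beta\sum_{0<j-i\le K}H_\alpha(x_i,x_j).$$
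By (ii) and (iii), for smooth $G$ with $|G|\le1$,
\begin{equation}\label{stein}
\E^a[\partial_\alpha G+GY]\lesssim K^{-1/2}.
\end{equation}

We show that $\partial_\alpha Y$ is nearly constant. Indeed,
$$\partial_\alpha Y=\sum_i(\alpha\alpha''+a_i\alpha\alpha')(x_i)+\beta\sum_{0<j-i\le K}(H_{\alpha\alpha'}-H_\alpha^2)(x_i,x_j).$$
The first sum is $\lesssim1/\ell$. The gradients of $H_{\alpha\alpha'}$ and $H_\alpha^2$ are $O(1/(\ell\langle x\rangle\langle x'\rangle))$, as one sees by separating the cases $|x-x'|\le\langle x\rangle/2$ and $|x-x'|>\langle x\rangle/2$. So replacing $(x_i,x_j)$ by $(i,j)$ costs $\lesssim1/\ell$. After this replacement the sum of $H_{\alpha\alpha'}$ vanishes, because $\sum_{0<|j-i|\le K}1/(i-j)=0$. Thus $\partial_\alpha Y+\mathcal I\lesssim1/\ell$, where $\mathcal I$ is deterministic and
$$0\le\mathcal I=\beta\sum_{0<j-i\le K}H_\alpha(i,j)^2\ll\frac1{\log^2K}\sum_{|i|\le2K}\sum_{j\ne i}\frac{\log^2(\langle i\rangle/\langle j\rangle)}{(i-j)^2}\ll\frac1{\log K}.$$

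Assume $\xi>0$, and let $\phi(s)=\E^ae^{i\xi u_k+isY}$. Since $\partial_\alpha u_k=1$, equation \eqref{stein} gives
$$\phi'(s)-(\xi-s\mathcal I)\phi(s)\lesssim(1+s)/\ell\qquad(s\ge0).$$
Take $s_*=2c\,\xi\log K$, with $c$ small enough that $s_*\mathcal I\le\xi$. Multiply by $\exp(-\xi s+\mathcal Is^2/2)$, which is at most $1$ on $[0,s_*]$, and integrate. Since $|\phi(s_*)|\le1$, we get $|\phi(0)|\lesssim e^{-\xi s_*/2}+s_*(1+s_*)/\ell$, as required.
\end{proof}

\subsection{From labelled points to the counting function}

For a local gas, define
$$\mathsf N=\max\{i:x_i\le0\},\qquad X_k=\sum_{|i|\le K}p_M(i)u_{k+i}.$$

\begin{lemma}\label{universal}
For $|t|\le T$, the ratio $\E e^{t(\mathsf N+1/2)}/\E e^{-tX_0}$ is the same for any two local gases, up to a factor $1+O(K^{-c})$. Here $c>0$ depends only on $\beta,T,B,\varepsilon$.
\end{lemma}

\begin{proof}
Put $Z_k(t)=\E e^{-tu_k}$, for $|k|\le3\Lambda$.

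\medskip\noindent\textbf{Laplace transforms.}
For real $|t|\le T+1$, we have
$$\log\frac{Z_k(t)}{\E e^{-tX_k}}=-t\int_0^1\E_s[u_k-X_k]\,ds,$$
where $\E_s$ is reweighted by $\exp(-t(su_k+(1-s)X_k))$. We compare this with the same expression for a second gas at $k=0$. By Lemma \ref{gaps}, the two integrands differ by
$$\E\Big[v_0-\sum_{|i|\le K}p_M(i)v_i\Big]\lesssim K^{-\theta/8}\sum_{|i|\le K^{1/4}}|i|\,p_M(i)+\frac M{K^{1/4}}+e^{-M}\lesssim\frac1M.$$
Here we used $\sum_{\mathbb Z}p_M(i)=\coth(\pi M)$. Hence $Z_0(t)/\E e^{-tX_0}$ is the same for all local gases, up to a relative error $\lesssim1/M$. Since $X_k-X_0\lesssim1/M$, comparing a gas with itself also gives
\begin{equation}\label{labels}
Z_k(t)/Z_0(t)-1\lesssim1/M.
\end{equation}
It is now enough to prove that, for $|t|\le T$,
\begin{equation}\label{sheppard}
\E e^{t\mathsf N}=Z_0(t)\Big(\frac{1-e^{-t}}t+O(K^{-c})\Big).
\end{equation}

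\medskip\noindent\textbf{Distribution functions.}
Fix $t$. Let $\pi_k$ be the law of $u_k$ after reweighting by $e^{-tu_k}$, and let $\phi_k(\xi)=Z_k(t-i\xi)/Z_k(t)$ be its characteristic function. By (i) and the convexity of $\log Z_0$, we have $Z_0(\tau)/Z_0(t)\le K^{2B|\tau-t|}$ for real $|\tau-t|\le1$.

Consider $(Z_k(\tau)-Z_0(\tau))/Z_0(t)$ on the complex disc $|\tau-t|\le\varepsilon/(8B)$. By \eqref{labels}, it is $O(M^{1/4})$ on the disc and $\lesssim M^{-3/4}$ on its real diameter. So \eqref{two} yields
$$\phi_k(\xi)-\phi_0(\xi)\lesssim M^{-1/4}\qquad\text{for }|\xi|\le\xi_0:=\varepsilon/(24B).$$
We also have $|\phi_k(\xi)-\phi_0(\xi)|\le4\Lambda|\xi|$. For $\xi_0\le|\xi|\le\Upsilon:=K^{1/10}$, Lemma \ref{shift} shows that $\phi_k$ and $\phi_0$ are both $O(K^{-c})$.

Esseen's smoothing and concentration inequalities \cite{Pe} bound the Kolmogorov distance between $\pi_k$ and $\pi_0$ by a constant times
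$$\int_{-\Upsilon}^\Upsilon\frac{|\phi_k-\phi_0|}{|\xi|}\,d\xi+\frac1\Upsilon\int_{-\Upsilon}^\Upsilon|\phi_0|\,d\xi .$$
The Erd\H{o}s--Tur\'an inequality \cite{KN} bounds the Kolmogorov distance between $\pi_0$ modulo $1$ and the uniform law by a constant times $1/\Upsilon+\sum_{1\le l\le\Upsilon/2\pi}|\phi_0(2\pi l)|/l$. Both quantities are $O(K^{-c})$, after decreasing $c$.

\medskip\noindent\textbf{Proof of \eqref{sheppard}.}
Let $\mathsf N'=\lfloor-u_0\rfloor$. We have $\{\mathsf N\ge k\}=\{u_k\le-k\}$ and $\{\mathsf N'\ge k\}=\{u_0\le-k\}$. Hence
$$\E e^{t\mathsf N}-\E e^{t\mathsf N'}=(1-e^{-t})\sum_{|k|\le3\Lambda}e^{tk}\big(\PP[u_k\le-k]-\PP[u_0\le-k]\big).$$
For $t\ge0$, we write
$$e^{tk}\PP[u_k\le-k]=Z_k(t)\int e^{t(u+k)}\one_{u+k\le0}\,d\pi_k(u),$$
and similarly for $u_0$. The integrand is bounded by $1$ and has total variation at most $2$. For $t<0$, we do the same with the complementary events. By \eqref{labels} and the bound on the Kolmogorov distance, the sum is $\lesssim K^{-c}Z_0(t)$. Finally,
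$$\E e^{t\mathsf N'}=Z_0(t)\int e^{-t\{-u\}}\,d\pi_0(u),$$
where $\{\cdot\}$ is the fractional part. Equidistribution modulo $1$ gives \eqref{sheppard}.
\end{proof}

\subsection{End of the proof}

We return to the setting of Proposition \ref{key}. Let $\PP^*$ be the law of the ensemble reweighted by $e^{th(x)+H}$, and put $\Theta=h(x)-h(x+iM/\rho(x))$. We have to compute $\E^*e^{-t\Theta}$.

We use the coordinate $\xi=\rho(x)(\lambda-x)$. In this coordinate, the equilibrium density $\tilde\rho$ satisfies $\tilde\rho(0)=1$, and $\tilde\rho'=O(1/D)$ on $[-4K,4K]$.

\medskip\noindent\textbf{Rigidity.}
Define
$$R=1+\sup_{x'\in\R}\frac{|h(x')-h(x)|}{(1+\rho(x)|x'-x|/K)^{1/2}}.$$
For each fixed $T'$, there is a constant $B'$ such that
\begin{equation}\label{R}
\E^*e^{T'R}\le K^{B'}.
\end{equation}
To see this, take a grid of points $y_l$, with $y_0=x$ and mass $1$ between neighbours. On the line, complete it with the edges and with $\pm\infty$, and give $\pm\infty$ the denominator of $\pm1$. Since $h+\int\rho$ is nondecreasing, it is enough to bound the supremum over the grid. By \eqref{rigid}, each fixed exponential moment of $h(y_l)-h(x)$ is at most $(2+|l|)^C$. By \eqref{doubling}, $1+\rho(x)|y_l-x|\gg|l|^{2/3}$. Markov's inequality and a union bound give $\PP^*[R>u]\le K^Ce^{-2T'u}$, which implies \eqref{R}.

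\medskip\noindent\textbf{Conditioning.}
Let $x_{-3K}$ be the first point to the right of $-3K$ in the coordinate $\xi$, and number the points consecutively from it. Let $\cF$ be generated by all the points other than the $x_i$ with $|i|<3K$. (If $x_{3K}$ does not exist, we condition on everything.) Define
$$\mathcal A=\{\E^*[e^{T'R}\mid\cF]\le K^{B'+1}\},\qquad\text{so that}\quad\PP^*[\mathcal A^c]\le1/K.$$
On $\mathcal A$, we have $R\ll\log K$ with conditional probability at least $1/2$. In particular $x_{\pm3K}=\pm3K+O(\log K)$. Given $\cF$, the remaining points have the original density, restricted to the ordered configurations in $(x_{-3K},x_{3K})$. Moreover $|u_i|,|\mathsf N|\le C_0R$, with $C_0$ an absolute constant.

Let $\chi$ be the square of a smooth function with values in $[0,1]$, equal to $1$ on $[-1,1]$ and to $0$ outside $(-2,2)$. Put $\omega=\prod_{|i|<3K}\chi(u_i/\Lambda)$. On $\mathcal A$, let $\mathbb Q$ be the probability measure proportional to
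$$\omega\,e^{-t\mathsf N}\,\PP^*[\,\cdot\mid\cF].$$
We claim that $\mathbb Q$ is a local gas, provided that $T'$ is large in terms of $T$, and $B$ is large in terms of $B'$.

Condition (i) follows from the cutoff and the definition of $\mathcal A$. Indeed, the normalizing constant of $\mathbb Q$ is at least $K^{-C}$, since $\omega=1$ when $R\ll\log K$.

For (ii), note that $h(x)-\mathsf N$ and $H$ are smooth functions of the free points, with partial derivatives $O(1/D)$. The same bound holds for the derivatives of the terms containing $a_\pm$. On the line, $W'(\lambda)/2$ is the principal value of $\int\rho(y)(\lambda-y)^{-1}dy$. So the logarithmic derivative of the density of $\mathbb Q$ in the variable $x_i$ is
\begin{equation}\label{force}
\beta\sum_{j\ne i}\frac1{x_i-x_j}-\beta\operatorname{p.v.}\!\int\frac{\tilde\rho(\xi)\,d\xi}{x_i-\xi}+\frac{\chi'(u_i/\Lambda)}{\Lambda\chi(u_i/\Lambda)}+O(1/D).
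\end{equation}
The sum is over all the points. On the circle it runs over the periodic extension, and the sum and the integral are taken symmetrically. The density is absolutely continuous in $x_i$ and vanishes when $x_i$ meets a neighbour, so integration by parts produces no boundary term.

On the support of $\mathbb Q$ we have $R\ll\Lambda$. Indeed, the increments of $h$ outside the block are determined by $\cF$, and those inside are $O(\Lambda)$. Let $|i|<2K$. By summation by parts, the terms of \eqref{force} with $|j-i|>K$ cancel the part $|\xi-x_i|>K$ of the integral, up to
$$O\Big(\frac\Lambda K+\int_K^\infty\frac{\Lambda(\xi/K)^{1/2}}{\xi^2}\,d\xi\Big)=O(\Lambda/K).$$
The rest of the integral is $O(K/D)$. Thus (ii) holds, and $e_i$ is the cutoff term plus $O(\Lambda/K)$.

Finally, $\chi'^2/\chi$ is bounded and vanishes on $[-1,1]$. Under any tilt, the second moment of the cutoff term is therefore
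$$\ll e^{10A\Lambda}\,\PP^*[R\ge\Lambda/C_0\mid\cF]\le e^{10A\Lambda-T'\Lambda/C_0}K^{B'+1}.$$
Taking $T'\ge11AC_0$ gives (iii), and the claim is proved.

\medskip\noindent\textbf{The universal factor.}
We evaluate $\Theta$ on the support of $\mathbb Q$, using \eqref{theta}. By summation by parts, the part of $\nu$ outside the block contributes $\lesssim M/K$. The integral of $g(\xi/M)\tilde\rho(\xi)$ over $[-3K,3K]$ is $O(MK/D)$, because $g$ is odd. Since $g(\xi)=\one_{\xi\le0}-\frac12+\frac1\pi\arctan\xi$, Taylor's formula gives
$$\sum_{|i|<3K}g(x_i/M)=\mathsf N+\frac12+\sum_{|i|<3K}p_M(i)u_i+O(\Lambda^2/M).$$
Therefore $\Theta-(\mathsf N+\frac12+X_0)\lesssim1/M$.

Let $\Phi(t)$ be the ratio of Lemma \ref{universal} for one fixed local gas. We choose $B$ large enough to cover all four ensembles, so that $\Phi$ is common to them. On $\mathcal A$,
$$\frac{\E^*[\omega e^{-t\Theta}\mid\cF]}{\E^*[\omega\mid\cF]}=\frac{\E_{\mathbb Q}e^{t\mathsf N-t\Theta}}{\E_{\mathbb Q}e^{t\mathsf N}}=\frac{1+O(K^{-c})}{\Phi(t)}.$$
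By \eqref{R}, $\E^*[1-\omega\one_{\mathcal A}]\le2/K$. By \eqref{rigid}, $\E^*e^{-2t\Theta}\le M^C$ and $\E^*e^{-t\Theta}\ge M^{-C}$, where $C$ does not depend on $\varepsilon$. The Cauchy--Schwarz inequality then shows that inserting $\omega\one_{\mathcal A}$ changes $\E^*e^{-t\Theta}$ by a relative error $O(M^{2C}K^{-1/2})$. We fix $\varepsilon$ so small that this is $O(K^{-1/4})$. We obtain
\begin{equation}\label{almost}
\log\E e^{th(x)+H}-\log\E e^{th(x+iM/\rho(x))+H}=\log\Phi(t)+O(K^{-c}).
\end{equation}

It remains to identify $\Phi$. Apply \eqref{almost} to the Circular Ensemble with $n=K^4$ and $H=0$. By \eqref{morris}, the first term is
$$\log A_\beta(t)+\frac{t^2\log n}{2\beta\pi^2}+O(1/n).$$
By Proposition \ref{smooth} and \eqref{covh}, the second term is
$$-\frac{t^2}{2\beta\pi^2}\log(1-e^{-4\pi M/n})+O(M^{-1/2})=\frac{t^2}{2\beta\pi^2}\log\frac n{4\pi M}+O(M^{-1/2}).$$
Hence $\log\Phi(t)=\log A_\beta(t)+t^2\log(4\pi M)/(2\beta\pi^2)+O(K^{-c})$. Substituting this in \eqref{almost} proves Proposition \ref{key}. \qed

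\end{document}
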